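# Moment-SoS Methods for Nonconvex Vectorial Variational Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The infimum of a nonconvex integral functional of vector-valued maps can be approached from above by finite elements. The available lower bounds, which rest on polyconvexity or on occupation measures, do not reach it in general. We close this gap for Dirichlet problems on a cube with coercive integrands of $p$-growth, in all dimensions. We replace the unknown microstructure by a chain of transport plans and write the conditions linking their marginals as moment equations. For polynomial integrands, the resulting semidefinite programs give guaranteed lower bounds that converge to the infimum. In particular, quasiconvex envelopes are computable to any prescribed accuracy. The main step shows that Morrey's quasiconvexity condition can be tested on trigonometric polynomials of degree $N$, with an error of order $(\log N)^{-1/2}$. We also prove that finite elements of size $h$ always converge in energy like a negative power of $\log(1/h)$, and we give an example where they converge no faster than such a power.

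## 1 Introduction

Integral functionals that are not convex in the gradient describe phase transitions in solids, composite materials and optimal designs. Their minimizing sequences may oscillate on arbitrarily many length scales, so that even the minimal value is hard to determine [2, 9, 22].

The model problem is the following. Given $\Omega=(0,1)^n$ and an integrand $f$, find

$$I:=\inf\Big\{\int_\Omega f(x,u,\nabla u)\,dx\ :\ u\in W^{1,p}_0(\Omega;\mathbb R^m)\Big\}.\tag{1}$$

For an integrand $f(A+\nabla u)$, the number $I$ is the value $f^{qc}(A)$ of the quasiconvex envelope in the sense of Morrey [9, 23]. The difficult case is $n,m\ge2$. When $m\geq 3$, quasiconvexity differs from rank-one convexity [29] and has no local characterization [18]. Finding a way to verify it is a long-standing problem [2].

Numerical methods bound $I$ from both sides, but the two sides need not meet. Polyconvex envelopes give lower bounds [3], and laminates give upper bounds [11]. Finite element values $I_h$ do converge to $I$. Their rates are known only for special energies whose optimal microstructure is understood [7, 22]. The slowest such behavior known to us is that of the Tartar square, roughly $\exp(-c\sqrt{\log(1/h)})$; see [7], and [28] for a lower bound in the model with surface energy. Without a general rate, a finite element computation certifies no lower bound.

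Moment methods were brought to (1) in order to obtain such bounds [6, 16]. They optimize over the occupation measure, that is, the law of $(x,u(x),\nabla u(x))$. They are sharp for classes of scalar, one-dimensional and convex problems [13, 14, 17]. For vectorial problems, Korda and Rios-Zertuche [17] and Fantuzzi and Tobasco [13] showed that a gap remains at every order. The missing constraints include those satisfied by gradient Young measures, which are themselves expressed through quasiconvex functions [15]. Fantuzzi and Fuentes [12] apply the moment hierarchy after a finite element discretization, which bounds $I_h$ from below, but not $I$. To our knowledge, it has been open whether any algorithm produces lower bounds converging to $I$.

We answer this question positively. Our semidefinite formulation follows the treatment of optimal transport by Mula and Nouy [24], which builds on Lasserre's work [20]. There, plans are handled through their moments, and an unknown marginal shared by several plans becomes a family of linear equations. We apply this to a chain of plans, one for each range of length scales. The results are as follows.

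- If $g$ has an $H$-Lipschitz gradient and satisfies Morrey's inequality for trigonometric polynomials of degree $N$, then $g+2H\sqrt{n/\log N}\,|\cdot|^2$ is quasiconvex (Theorem 3.2).
- For polynomial $f$, a hierarchy of semidefinite programs gives lower bounds whose supremum is $I$ (Theorem 6.1).
- For every $f$ satisfying Assumption 2.1, $I_h-I\le C(\log(1/h))^{-c}$. Consequently $I$ is computable from $f$ (Section 7).
- There is a semi-algebraic energy with $I_h-I\ge c(\log(1/h))^{-8}$ (Theorem 8.1).

Several tools come from elsewhere. Relating martingales to separated frequency blocks goes back to Bourgain [4], and averaging over translations and dilations follows Petermichl [26]. Müller [25] approximated nearly diagonal gradients by martingales, and Theorem 3.1 can be read as a counterpart for arbitrary gradients. Lemma 4.1 uses Lipschitz truncation in the manner of Lewis [21]. Lemma 5.2 adapts a mollification argument of Krylov [19].

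Section 2 fixes the setting. Section 3 approximates gradient fields by martingales. Section 4 introduces the generalized moment problem, and Section 5 compares its value with $I$. Section 6 gives the semidefinite hierarchy. Section 7 draws consequences for finite elements and computability, and Section 8 contains the example.

## 2 Notation and assumptions

We write $\mathbb M=\mathbb R^{m\times n}$ and $Z=\overline\Omega\times\mathbb R^m\times\mathbb M$, with points $z=(x,y,\xi)$. Norms on finite-dimensional spaces are Euclidean unless indicated. For $g:Z\to\mathbb R$ we set

$$\mathcal E(g,u)=\int_\Omega g(x,u(x),\nabla u(x))\,dx .$$

**Assumption 2.1.** There are $p\in(1,\infty)$ and $\Lambda\ge1$ such that, for all $z,z'\in Z$,

$$|\xi|^p\le f(z)\le\Lambda(1+|y|^p+|\xi|^p),\qquad |f(z)-f(z')|\le\Lambda(1+|z|+|z'|)^p|z-z'| .$$

The usual coercivity condition $f\ge c|\xi|^p-C$ reduces to this one after adding a constant to $f$ and rescaling. Smooth boundary data can be absorbed into $f$. We put $p'=p/(p-1)$. The letters $c,C$ denote positive constants depending only on $n,m,p,\Lambda$. They all come from explicit inequalities and can be computed from these data.

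For $h=2^{-j}$, the hyperplanes on which a coordinate, or a difference of two coordinates, lies in $h\mathbb Z$ cut $\Omega$ into congruent simplices. Let $S_h$ be the space of continuous $\mathbb R^m$-valued maps that are affine on each simplex and vanish on $\partial\Omega$. These spaces are nested, and nodal interpolation increases Lipschitz constants by a factor of at most $C$. We set $I_h=\min_{u\in S_h}\mathcal E(f,u)$, so that $0\le I\le I_h\le\Lambda$.

Let $Q=[-\frac12,\frac12]^n$. Let $V_N$ be the space of $\mathbb Z^n$-periodic trigonometric polynomials with values in $\mathbb R^m$ and frequencies $0<|q|_\infty\le N$. A continuous function $g:\mathbb M\to\mathbb R$ is *quasiconvex* if

$$\int_Q g(\xi+\nabla\varphi(\theta))\,d\theta\ge g(\xi)\tag{2}$$

for all $\xi\in\mathbb M$ and all periodic Lipschitz maps $\varphi$. We call it *$N$-quasiconvex* if (2) holds for all $\xi\in\mathbb M$ and all $\varphi\in V_N$.

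## 3 Gradient fields as martingales

### 3.1 Construction

Let $u\in H^1_{loc}(\mathbb R^n;\mathbb R^m)$ be $\mathbb Z^n$-periodic, and write $\|\cdot\|_2$ for the $L^2$ norm over a period. Fix $N\ge2$ and $r>0$. Take $x_0$ uniform on $\Omega$ and $\theta_1,\theta_2,\dots$ uniform on $Q$, all independent. Let $\mathcal F_k$ be generated by $x_0,\theta_1,\dots,\theta_k$, and define

$$r_k=rN^{1-k},\qquad x_k=x_{k-1}+r_k\theta_k,\qquad x_\infty=\lim_k x_k,\qquad u_k(x)=\mathbb E\,u(x+x_\infty-x_k).$$

Each $x_k$, including $x_\infty$, is uniform modulo $\mathbb Z^n$. The sequence $\nabla u_k(x_k)=\mathbb E[\nabla u(x_\infty)\mid\mathcal F_k]$ is a martingale that converges to $\nabla u(x_\infty)$ in $L^2$. Its $k$-th increment is $D_k(x_{k-1},\theta_k)$, where

$$D_k(x,\theta)=\nabla u_k(x+r_k\theta)-\nabla u_{k-1}(x)$$

has mean zero in $\theta$.

Let $\Pi$ be the orthogonal projection of $L^2(Q;\mathbb M)$ onto $\nabla V_N$. Define $\varphi_k\in V_N$ by $\nabla\varphi_k=\Pi D_k(x_{k-1},\cdot)$, and set

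$$X_0=\nabla u_0(x_0),\qquad X_k=X_{k-1}+\nabla\varphi_k(\theta_k).$$

This is again a martingale. Since $\Pi$ is a contraction, it converges in $L^2$, and $\mathbb E|X_\infty|^2\le\|\nabla u\|_2^2$.

The map $\varphi_k$ is $\mathcal F_{k-1}$-measurable, so (2) can be applied conditionally at each step. Hence

$$\mathbb E\,g(X_\infty)\ge\mathbb E\,g(X_0)\tag{3}$$

for every $N$-quasiconvex $g$ of at most quadratic growth. The same holds if $g$ depends measurably on $x_0$ with a uniform growth bound. For a good choice of $r$, the projections lose little, however many scales $u$ contains.

**Theorem 3.1 (Martingale approximation).** *For every $\bar r>0$ there is $r\in[\bar r/N,\bar r]$ such that*

$$\mathbb E\,|X_\infty-\nabla u(x_\infty)|^2\le\frac{4n}{\log N}\,\|\nabla u\|_2^2 .$$

*Proof.* Expand

$$\nabla u(x)=\sum_{\omega\in\mathbb Z^n\setminus\{0\}}\Big(a_\omega\otimes\frac{\omega}{|\omega|}\Big)e^{2\pi i\omega\cdot x},\qquad\sum_\omega|a_\omega|^2=\|\nabla u\|_2^2 .$$

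Write $\operatorname{sinc}t=\sin(\pi t)/(\pi t)$. For $s\in\mathbb R^n$, the function $e^{2\pi is\cdot\theta}$ on $Q$ has Fourier coefficients $c_q(s)=\prod_i\operatorname{sinc}(s_i-q_i)$. The numbers $c_q(s)^2$ form a product probability distribution on $\mathbb Z^n$. The map $u\mapsto u_k$ is the Fourier multiplier $\mu_k(\omega)=\prod_{j>k}c_0(r_j\omega)$, and

$$\mu_k(\omega)^2\le\min\Big(1,\frac{n}{\pi^2r_{k+1}^2|\omega|^2}\Big).\tag{4}$$

The discarded parts $(\mathrm{Id}-\Pi)D_k$ are martingale differences, hence orthogonal for different $k$. For fixed $k$, different frequencies $\omega$ are orthogonal because $x_{k-1}$ is uniform. For $0<|q|_\infty\le N$, the projection $\Pi$ multiplies the $q$-th coefficient on the right by $q\otimes q/|q|^2$. It removes all other coefficients. Therefore

$$\mathbb E|X_\infty-\nabla u(x_\infty)|^2=\sum_\omega|a_\omega|^2\sum_{k\ge1}\mu_k(\omega)^2\,\Delta(r_k\omega),\qquad\Delta(s)=\sum_{q\ne0}c_q(s)^2\,\delta_q(s).\tag{5}$$

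Here $\delta_q(s)$ is the squared sine of the angle between $q$ and $s$ if $|q|_\infty\le N$, and $\delta_q(s)=1$ otherwise.

For every $s$,

$$\Delta(s)\le1-c_0(s)^2\le\min(1,\pi^2|s|^2/3)\le2|s| .$$

Now let $1\le|s|\le N/2$. We claim that $\delta_q(s)\le\min(1,|q-s|^2/|s|^2)$. Indeed, the sine equals $\operatorname{dist}(s,\mathbb Rq)/|s|$, while $|q|_\infty>N$ forces $|q-s|\ge|s|$. It follows that

$$\Delta(s)\le\frac1{\pi^2}\sum_{i=1}^n\sum_{j\in\mathbb Z}\min\Big(\frac1{(s_i-j)^2},\frac1{|s|^2}\Big)\le\frac n{\pi^2}\Big(\frac1{|s|^2}+\frac4{|s|}\Big)\le\frac n{|s|}.$$

We bounded each inner sum by the maximum of the summand plus its integral. The bound $\Delta(s)\le n/|s|$ is trivial for $|s|<1$.

Using (4) when $r_k|\omega|>N/2$, we obtain $\mu_k(\omega)^2\Delta(r_k\omega)\le W(r_k|\omega|)$, where

$$W(t)=\min\Big(2t,\frac nt\Big)+\frac{nN^2}{\pi^2t^2}\mathbf 1_{t>N/2},\qquad\int_0^\infty W(t)\frac{dt}t=2\sqrt{2n}+\frac{2n}{\pi^2}\le4n .$$

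As $r$ runs through $[\bar r/N,\bar r]$, the ranges of $r_1,r_2,\dots$ tile $(0,\bar r]$. The average of (5) with respect to the probability measure $dr/(r\log N)$ is therefore at most $4n\|\nabla u\|_2^2/\log N$. Some $r$ satisfies this bound. ∎

### 3.2 A finite-dimensional test for quasiconvexity

**Theorem 3.2.** *Let $g:\mathbb M\to\mathbb R$ have an $H$-Lipschitz gradient, and let $N\ge2$. If $g$ is $N$-quasiconvex, then $g+2H\sqrt{n/\log N}\,|\cdot|^2$ is quasiconvex.*

*Proof.* Fix $A\in\mathbb M$ and a periodic Lipschitz map $u$. The function $\tilde g(\xi)=g(A+\xi)-g(A)-\nabla g(A)\cdot\xi$ is $N$-quasiconvex, and

$$|\tilde g(\xi)-\tilde g(\xi')|\le\tfrac H2(|\xi|+|\xi'|)|\xi-\xi'| .$$

Theorem 3.1, inequality (3) and the Cauchy–Schwarz inequality give

$$\int_Qg(A+\nabla u)-g(A)=\mathbb E\,\tilde g(\nabla u(x_\infty))\ge\mathbb E\,\tilde g(X_0)-2H\sqrt{n/\log N}\,\|\nabla u\|_2^2 .$$

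Let $\bar r\to\infty$. By (4), $X_0\to0$ in $L^2$, so $\mathbb E\,\tilde g(X_0)\to0$. The claim follows because $\int_Q|A+\nabla u|^2-|A|^2=\|\nabla u\|_2^2$. ∎

**Remark 3.3.** Call $g$ strongly quasiconvex if $g-\varepsilon|\cdot|^2$ is quasiconvex for some $\varepsilon>0$. For $g$ with an $H$-Lipschitz gradient, this holds exactly when $g-\varepsilon|\cdot|^2$ is $N$-quasiconvex for some $\varepsilon$ and $N$ with $2(H+2\varepsilon)\sqrt{n/\log N}<\varepsilon$. This is an inequality in finitely many real variables. It does not conflict with nonlocality [18], since the amplitude of $\varphi\in V_N$ is unrestricted.

## 4 A generalized moment problem

### 4.1 Reduction to Lipschitz integrands

For $L\ge1$, let

$$F(z)=\min_{z'\in Z}\big(f(z')+L|z-z'|\big).$$

This function is $L$-Lipschitz and satisfies $0\le F\le f$. The next lemma controls the effect of replacing $f$ by $F$.

**Lemma 4.1.** *There are constants $\alpha>0$ and $C_0\ge1$, depending only on $n,m,p,\Lambda$, with the following property. Let $\lambda\ge1$ and $L=C_0\lambda^p$. For every $u\in W^{1,1}_0(\Omega;\mathbb R^m)$ there is a $C\lambda$-Lipschitz map $v$, vanishing on $\partial\Omega$, such that*

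$$\mathcal E(f,v)\le\mathcal E(F,u)+C\lambda^{-\alpha}.$$

*If $u\in S_h$, one can take $v\in S_h$.*

*Proof.* We may assume $\mathcal E(F,u)\le\Lambda$, since otherwise $v=0$ works. Let $w=|\nabla u|$, extended by zero, and let $\mathcal Mw$ be its maximal function. We use the standard estimates behind Lipschitz truncation [1, 10]. At Lebesgue points of $u$,

$$|u(x)-u(x')|\le C|x-x'|\big(\mathcal Mw(x)+\mathcal Mw(x')\big),\qquad|u(x)|\le C\operatorname{dist}(x,\partial\Omega)\,\mathcal Mw(x).$$

Moreover, $|\{\mathcal Mw>2t\}|\le Ct^{-1}\int_{w>t}w$. By Lipschitz extension, there is a $Ct$-Lipschitz map $v_t$ that vanishes on $\partial\Omega$ and equals $u$ almost everywhere on $\Omega\cap\{\mathcal Mw\le2t\}$.

If $u\in S_h$, then $w$ is constant on simplices. Hence $\mathcal Mw(x)\le C\mathcal Mw(x')$ for $x,x'$ in the same closed simplex. In this case we extend $u$ from the union of the closed simplices meeting $\{\mathcal Mw\le2t\}$, and then interpolate. This gives $v_t\in S_h$ with the same properties.

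Choose $C_0$ so large that $F(z)=f(z)$ whenever $|y|+|\xi|\le C\lambda$. This is possible by Assumption 2.1: use the Lipschitz bound for $|z-z'|\le1$, and $f(z)\le L$ for $|z-z'|>1$. For all $z$, distinguishing $|\xi'|\ge|\xi|/2$ from $|\xi'|<|\xi|/2$ gives

$$F(z)\ge2^{-p}\Psi(|\xi|),\qquad\Psi(t):=t\min(t,\lambda)^{p-1}.$$

The set $\{\mathcal Mw>2t\}$ contains $\{w>2t\}$ up to a null set. For $1\le t\le\lambda$ we thus have

$$\mathcal E(f,v_t)\le\mathcal E(F,u)+Ct^{p-1}\int_{w>t}w-2^{-p}\int_{w>2t}\Psi(w).$$

Let $J=\lfloor\log_2\lambda\rfloor$, $b_j=2^{j(p-1)}\int_{w>2^j}w$ and $s_j=\sum_{i=j}^Jb_i$, with $s_{J+1}=0$. Summing a geometric series gives $s_j\le C\int_{w>2^j}\Psi(w)$. Hence $s_0\le C$, and

$$\mathcal E(f,v_{2^j})\le\mathcal E(F,u)+C(b_j-c\,s_{j+1}),\qquad0\le j\le J.$$

If $b_j\le c\,s_{j+1}$ for some $j<J$, take $v=v_{2^j}$. Otherwise $s_j\ge(1+c)s_{j+1}$ for all $j<J$, so $b_J\le C(1+c)^{-J}$. We then take $v=v_{2^J}$. The lemma holds with $\alpha=\log_2(1+c)$. ∎

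### 4.2 Formulation

All parameters are now determined by one integer $K\ge1$. Set $\beta=pp'+2$ and

$$N=2^K,\qquad h_0=N^{-3},\qquad\lambda=K^{1/(5(\alpha+\beta))},\qquad L=C_0\lambda^p,\qquad\gamma=\frac{\alpha}{5(\alpha+\beta)} .$$

For $g:Z\to\mathbb R$ and $\varphi\in V_N$, define

$$\mathcal Ag(z,\varphi)=\int_Qg(x,y,\xi+\nabla\varphi(\theta))\,d\theta,\qquad Tg(z)=\inf_{\varphi\in V_N}\mathcal Ag(z,\varphi).$$

**A priori bounds.** The functions $g_k=T^kF$ decrease with $k$ and are $L$-Lipschitz. They satisfy

$$L|\xi|-L^{p'}\le g_k(z)\le\Lambda+L|y|+L|\xi| .\tag{6}$$

The upper bound comes from the choice $z'=(x,0,0)$. The lower bound holds for $F$ by Young's inequality, and $T$ preserves it by Jensen's inequality.

Put $\Gamma=\Lambda+L^{p'}$, and note that $L\le\Gamma\le CK$. By (6), the infimum defining $Tg_k(z)$ is attained. Comparison with $\varphi=0$ shows that a minimizer has $\|\nabla\varphi\|_{L^1}\le|y|+2|\xi|+\Gamma$. Bounding each Fourier coefficient by this norm, we get

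$$\|\varphi\|_\infty+\|\nabla\varphi\|_\infty+N^{-1}\|\nabla^2\varphi\|_\infty\le CN^n(|y|+|\xi|+\Gamma).\tag{7}$$

In the same way, the minimum

$$\rho_K:=\min_{v\in S_{h_0}}\mathcal E(g_K,v)$$

is attained at some $v_0$ with $\|\nabla v_0\|_{L^1}\le\Gamma$. Hence $\|v_0\|_{W^{1,\infty}}\le CN^{3n}\Gamma$.

Each use of (7) multiplies the bound on $|y|+|\xi|+\Gamma$ by at most $CN^n$. A point $z'$ attaining $F(z)$ satisfies $|z-z'|\le\Lambda+|y|+|\xi|$. All quantities reached from $v_0$ in $K$ such steps are therefore bounded by

$$R:=2^{C_1K^2},$$

where $C_1$ is a sufficiently large integer constant.

**The plans and their marginals.** We use nodal values as coordinates on $S_{h_0}$ and real Fourier coefficients as coordinates on $V_N$. Consider the sets

$$\mathcal X_0=S_{h_0},\qquad\mathcal X_1=\dots=\mathcal X_K=Z\times V_N,$$

$$\mathcal X_{K+1}=\{(z,z',t)\in Z\times Z\times\mathbb R:\ t\ge0,\ t^2\ge|z-z'|^2\},$$

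each intersected with the closed ball of radius $R$. They are compact basic semi-algebraic sets.

The unknowns are probability measures $\pi_k$ on $\mathcal X_k$. We require that, for all $g\in C(Z)$ and $1\le k\le K$,

$$\int g(z)\,d\pi_1=\int\mathcal E(g,v)\,d\pi_0(v),\qquad\int g(z)\,d\pi_{k+1}=\int\mathcal Ag(z,\varphi)\,d\pi_k .\tag{8}$$

Thus the first marginal of each plan is the measure produced by the preceding one. The problem is to

$$\text{minimize }\int\big(f(z')+Lt\big)\,d\pi_{K+1}\quad\text{subject to (8).}\tag{9}$$

**Theorem 4.2.** *The optimal value of (9) is $\rho_K$.*

*Proof.* For feasible measures, (8) and $\mathcal Ag_k\ge g_{k+1}$ give

$$\int(f(z')+Lt)\,d\pi_{K+1}\ge\int g_0\,d\pi_{K+1}\ge\int g_1\,d\pi_K\ge\dots\ge\int g_K\,d\pi_1\ge\rho_K .$$

Conversely, take $\pi_0=\delta_{v_0}$. For $1\le k\le K$, let $\pi_k$ have the $z$-marginal prescribed by (8), with $\varphi$ a measurable choice of minimizer of $\mathcal Ag_{K-k}(z,\cdot)$. For $\pi_{K+1}$, choose measurably a point $z'$ attaining $F(z)$, and set $t=|z-z'|$. The a priori bounds show that these measures are supported on the sets $\mathcal X_k$. All the inequalities above are then equalities. ∎

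## 5 Error estimate

**Theorem 5.1.** *There is a constant $C_*$, depending only on $n,m,p,\Lambda$, such that for all $K\ge1$ and all dyadic $h\le2^{-C_*K^3}$,*

$$\rho_K-C_*K^{-\gamma}\le I\le I_h\le\rho_K+C_*K^{-\gamma}.$$

The martingale of Section 3 has infinitely many steps, whereas (9) allows only $K$. The following lemma bridges this difference, with a bound that does not depend on $N$.

**Lemma 5.2.** *Let $g:\mathbb M\to\mathbb R$ be $L$-Lipschitz, and suppose that $T^Kg\ge g-B$ for some $B>0$. For every $\delta>0$ there is an $L$-Lipschitz function $G$ such that*

$$T^Kg-L\delta\le G\le g+L\delta$$

*and $G+\kappa|\cdot|^2$ is $N$-quasiconvex, where $\kappa=C\big(BL/(K\delta^3)\big)^{1/2}$.*

*Proof.* Let $G$ be the convolution of $K^{-1}\sum_{k=0}^{K-1}T^kg$ with a standard mollifier of radius $\delta$. The stated bounds on $G$ hold, and $\|\nabla^4G\|_\infty\le CL\delta^{-3}$. Average the inequalities $\int_QT^kg(\xi+\nabla\psi)\ge T^{k+1}g(\xi)$ over $k$, and mollify. This gives

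$$\int_QG(\xi+\nabla\psi)\ge G(\xi)-\frac BK\qquad\text{for all }\xi\in\mathbb M,\ \psi\in V_N .\tag{10}$$

Fix $\varphi\in V_N\setminus\{0\}$, and define

$$\mathcal LG(\xi)=\|\nabla\varphi\|_2^{-2}\Big(\int_QG(\xi+\nabla\varphi)-G(\xi)\Big).$$

Since $\nabla\varphi$ has mean zero, Taylor's formula gives $\|\mathcal LG\|_\infty\le\frac12\|\nabla^2G\|_\infty$. The operator $\mathcal L$ commutes with derivatives, so $\|\mathcal L^2G\|_\infty\le CL\delta^{-3}$.

For $\tau>0$, let $\psi$ be a sum of independent uniform translates of $\varphi$, where the number of terms is Poisson with mean $\tau/\|\nabla\varphi\|_2^2$. Every realization of $\psi$ lies in $V_N$. At each fixed point, $\nabla\psi$ has the law at time $\tau$ of the compound Poisson process with generator $\mathcal L$. Taking expectations in (10) and expanding in $\tau$, we obtain

$$-\frac BK\le e^{\tau\mathcal L}G(\xi)-G(\xi)\le\tau\,\mathcal LG(\xi)+C\tau^2L\delta^{-3}.$$

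The choice $\tau=(B\delta^3/(KL))^{1/2}$ gives $\mathcal LG\ge-\kappa$. This is inequality (2) for $G+\kappa|\cdot|^2$ and $\varphi$. ∎

*Proof of Theorem 5.1.*

**Lower bound.** Apply Lemma 4.1 to a near-minimizer of (1). We get a $C\lambda$-Lipschitz map $u$, vanishing on $\partial\Omega$, with $\mathcal E(F,u)\le \mathcal E(f,u)\le I+C\lambda^{-\alpha}$. Extend $u$ periodically and apply Theorem 3.1 with $\bar r=1/N$.

Let $\bar x\in\Omega$ be $x_\infty$ reduced modulo $\mathbb Z^n$. We have $|x_\infty-x_0|\le C/N$, so $\bar x=x_\infty$ outside an event of probability at most $C/N$. It follows that $\mathbb E|x_0-\bar x|\le C/N$. Also $|u_0(x_0)-u(\bar x)|\le C\lambda/N$. Since $\bar x$ is uniform and $F$ is $L$-Lipschitz,

$$\mathbb E\,F(x_0,u_0(x_0),X_\infty)\le\mathcal E(F,u)+CL\lambda K^{-1/2}.$$

Apply Lemma 5.2 to $g=F(x_0,u_0(x_0),\cdot)$ with $\delta=K^{-1/5}$. By (6) we can take $B=\Gamma+CL\lambda\le C\lambda^{pp'}$. Then $\kappa\le C\lambda^{pp'}K^{-1/5}$. The resulting $G$ depends continuously on $x_0$, so (3) applies to $G+\kappa|\cdot|^2$. It yields

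$$\begin{aligned}\mathcal E(g_K,u_0)&=\mathbb E\,g_K(x_0,u_0(x_0),X_0)\\&\le\mathbb E\,F(x_0,u_0(x_0),X_\infty)+2L\delta+\kappa\|\nabla u\|_2^2\\&\le I+C\lambda^{-\alpha}+C\lambda^\beta K^{-1/5}\ \le\ I+CK^{-\gamma}.\end{aligned}$$

It remains to replace $u_0$ by an element of $S_{h_0}$. The map $u_0$ is the average of the $C\lambda$-Lipschitz map $u_1$ over cubes of side $r\ge N^{-2}$. Hence $\|\nabla^2u_0\|_\infty\le C\lambda N^2$. In addition, $|u_0|\le C\lambda/N$ within distance $1/N$ of $\partial\Omega$.

Let $v\in S_{h_0}$ interpolate $\min(1,N\operatorname{dist}(\cdot,\partial\Omega))\,u_0$. This map is $C\lambda$-Lipschitz. Outside a boundary layer of volume $C/N$, it satisfies $|v-u_0|+|\nabla v-\nabla u_0|\le C\lambda/N$. Therefore

$$\rho_K\le\mathcal E(g_K,v)\le\mathcal E(g_K,u_0)+CL\lambda/N\le I+CK^{-\gamma}.$$

**Upper bound.** Let $M=RN^2$ and $h_k=h_0M^{-2k}$. Starting from the minimizer $v_0$, we construct maps $v_k\in S_{h_k}$ such that

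$$\mathcal E(g_{K-k-1},v_{k+1})\le\mathcal E(g_{K-k},v_k)+CL\Gamma/N,\qquad0\le k<K.\tag{11}$$

Let $S$ be a simplex of the mesh $h_k$, with barycenter $x_S$. Put $z_S=(x_S,v_k(x_S),\nabla v_k|_S)$, and choose $\varphi$ attaining $Tg_{K-k-1}(z_S)$. With $\ell=h_k/M$, let $\psi$ be the interpolant on the mesh $h_{k+1}=\ell/M$ of

$$x\mapsto\min\big(1,\operatorname{dist}(x,\partial S)/\ell\big)\;\ell\,\varphi(x/\ell).$$

It vanishes on $\partial S$. We set $v_{k+1}=v_k+\psi$ on $S$.

We have $\|\psi\|_{W^{1,\infty}}\le C\|\varphi\|_{W^{1,\infty}}$, with $C$ independent of $M$. The a priori bounds of Section 4.2 therefore apply to this construction, for $C_1$ large enough. In particular, $\|\nabla v_k\|_\infty$ and the left side of (7) are at most $R$.

The cubes of the grid $\ell\mathbb Z^n$ inside $S$ on which the cutoff equals one cover all but a fraction $C/M$ of $S$. Each such cube is a period of $\varphi(\cdot/\ell)$, and on it $|\nabla\psi-\nabla\varphi(\cdot/\ell)|\le CNR/M=C/N$. Hence

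$$\frac1{|S|}\int_Sg_{K-k-1}\big(x_S,v_k(x_S),\nabla v_{k+1}\big)\,dx\le g_{K-k}(z_S)+CL/N+CLR/M .$$

We now restore the true values of the first two arguments on both sides and sum over $S$. This costs at most $CLh_k(1+\|\nabla v_k\|_{L^1})+L\ell R$, which is at most $CL\Gamma/N$. For $k=0$ we use $\|\nabla v_0\|_{L^1}\le\Gamma$, and for $k\ge1$ we use $h_kR\le1/N$. This proves (11).

Summing (11) gives $\mathcal E(F,v_K)\le\rho_K+CK^32^{-K}$. The finite element case of Lemma 4.1 then gives $I_{h_K}\le\rho_K+CK^{-\gamma}$. Finally, $h_K\ge2^{-CK^3}$ and the spaces $S_h$ are nested. ∎

## 6 The moment-SoS hierarchy

Suppose now that $f$ is a polynomial. If $g$ is a polynomial in $z$, then $\mathcal E(g,\cdot)$ and $\mathcal Ag$ are polynomials on $\mathcal X_0$ and $\mathcal X_1$, of degree at most $\deg g$. Thus (8) becomes a family of linear equations between moments.

Write $\mathcal X_k=\{P_{k,j}\ge0\text{ for all }j\}$, where the finite list of polynomials $P_{k,j}$ includes $1$ and $R^2-|\cdot|^2$. Let $2d\ge\max(2,\deg f)$. The relaxation of order $d$ has as unknowns linear functionals $\ell_0,\dots,\ell_{K+1}$ on polynomials of degree at most $2d$. It minimizes $\ell_{K+1}(f(z')+Lt)$ under the following conditions.

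1. *Positivity.* We require $\ell_k(1)=1$, and $\ell_k(P_{k,j}\,s^2)\ge0$ for all polynomials $s$ with $\deg(P_{k,j}s^2)\le2d$.
2. *Marginals.* We require $\ell_1(g)=\ell_0(\mathcal E(g,\cdot))$ and $\ell_{k+1}(g)=\ell_k(\mathcal Ag)$ for $1\le k\le K$ and all monomials $g(z)$ of degree at most $2d$.

This is a finite semidefinite program. We denote its value by $\rho_{K,d}$.

**Theorem 6.1 (No relaxation gap).** *Let $f$ be a polynomial satisfying Assumption 2.1. For each $K$, the values $\rho_{K,d}$ increase to $\rho_K$ as $d\to\infty$. Every number $\rho_{K,d}-C_*K^{-\gamma}$ is a lower bound for $I$, and*

$$I=\sup_{K,d}\big(\rho_{K,d}-C_*K^{-\gamma}\big).$$

*Proof.* Convergence in $d$ follows the argument of [24, Theorem 6.1], which we recall. Feasible measures for (9) give feasible functionals, so $\rho_{K,d}\le\rho_{K,d+1}\le\rho_K$. The ball constraint bounds every moment of degree at most $2j\le2d$ by $R^{2j}$ [24, Lemma 6.2]. Optimal functionals therefore exist, and a subsequence of them converges on every polynomial.

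The limits satisfy both conditions in all degrees. Putinar's theorem [27] states that a functional satisfying the positivity condition in all degrees, for a description containing a ball constraint, is integration against a measure on the set. We thus obtain probability measures $\pi_k$ on $\mathcal X_k$. They satisfy (8) for polynomials, and hence for continuous functions by the Weierstrass theorem. Their cost is $\lim_d\rho_{K,d}$, which is at least $\rho_K$ by Theorem 4.2.

Theorem 5.1 now gives $I-2C_*K^{-\gamma}\le\rho_K-C_*K^{-\gamma}\le I$, and the remaining claims follow. ∎

**Remark 6.2 (Piecewise polynomial integrands).** Suppose that $f$ satisfies Assumption 2.1 and is polynomial on each of finitely many closed basic semi-algebraic sets covering $Z$. Following [24, Section 3.3], write $\pi_{K+1}$ as a sum of positive measures, one for each set containing $z'$. Overlaps are harmless because $f$ is continuous, and the proof of Theorem 6.1 is unchanged. This covers multi-well energies $\min_i(|\xi-A_i|^2+c_i)$ with any number of wells.

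## 7 Finite elements and computability

The next two consequences of Theorem 5.1 do not require $f$ to be a polynomial.

**Corollary 7.1.** *Under Assumption 2.1, for all dyadic $h\le1/2$,*

$$0\le I_h-I\le C\,(\log(1/h))^{-\gamma/3}.$$

*Proof.* Apply Theorem 5.1 with the largest $K$ such that $h\le2^{-C_*K^3}$. If there is no such $K$, use $I_h-I\le\Lambda$. ∎

**Corollary 7.2.** *Fix $n,m,p,\Lambda$. There is an algorithm which, given $\varepsilon>0$ and arbitrarily accurate evaluations of an integrand satisfying Assumption 2.1, stops and returns $I$ within $\varepsilon$. In particular, it computes values of quasiconvex envelopes.*

*Proof.* Choose $h$ from Corollary 7.1 so that $I_h-I\le\varepsilon/2$. A minimizer for $I_h$ lies in the compact set $\{u\in S_h:\|\nabla u\|_{L^p}^p\le\Lambda\}$. Assumption 2.1 gives explicit Lipschitz bounds for the integrand and the energy on bounded subsets of $S_h$. Quadrature and a finite grid search then determine $I_h$ within $\varepsilon/2$. ∎

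## 8 An example with logarithmic convergence

We now show that the form of the rate in Corollary 7.1 cannot be improved. The construction combines a separately concave function of Burkholder's type [5], a staircase laminate as in [8], and a version of Müller's estimate [25].

### 8.1 The energy

Let $P(t)=t_+^3-(t-1)_+^3$, and define on $\mathbb R^2$

$$G(a,b)=P(\max(a,b))-\tfrac12|a-b|\,P'(\max(a,b)),\qquad\chi(a,b)=\min\big(1,\max(a,b,0)\big).$$

The function $G$ is symmetric and $C^1$, with $G(0,0)=0$. Direct differentiation gives

$$\partial_aG=\tfrac12P'(\max(a,b))-\tfrac12(a-b)_+P''(a),\qquad\partial_a^2G=-3(a-b)_+\mathbf 1_{(0,1)}(a).$$

In particular, $\nabla G$ has at most linear growth. Taylor's formula yields

$$\begin{aligned}G(a',b)-G(a,b)-\partial_aG(a,b)(a'-a)&=-3\int_a^{a'}(a'-s)(s-b)_+\mathbf 1_{(0,1)}(s)\,ds\\&\le-\tfrac12\big(\chi(a',b)-\chi(a,b)\big)_+^3 .\end{aligned}\tag{12}$$

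To see the inequality when $\chi(a',b)>\chi(a,b)$, restrict the integral to the interval between these two values. On it, $a'-s\ge\chi(a',b)-s$ and $s-b\ge s-\chi(a,b)$. The symmetric statement holds for a change of $b$.

Take $n=2$ and $m=3$. Let

$$\mathcal K_0=(\{-1\}\times[0,1])\cup([0,1]\times\{-1\})\cup\{(1,1)\},$$

$$\mathcal K=\left\{\begin{pmatrix}a&0\\0&b\\ \sigma_1&\sigma_2\end{pmatrix}:\ (a,b)\in\mathcal K_0,\ \ \sigma_1+\sigma_2=G(a,b),\ \ |\sigma_1|,|\sigma_2|\le5\right\}.$$

The set $\mathcal K$ is compact and semi-algebraic. The integrand $f(\xi)=\operatorname{dist}(\xi,\mathcal K)^2$ satisfies Assumption 2.1 with $p=2$, up to the normalization of Section 2.

### 8.2 The rate

**Theorem 8.1.** *For this integrand, $I=0$ and $I_h\ge c\,(\log(1/h))^{-8}$ for all small dyadic $h$.*

*Proof.*

**The infimum is zero.** Let $\delta$ be the inverse of a positive integer. Start at $(a,b)=(0,0)$ with $\sigma_1=\sigma_2=0$. From $(t,t)$, split $a$ into the values $t+\delta$ and $-1$, preserving the mean. From $(t+\delta,t)$, split $b$ into $t+\delta$ and $-1$ in the same way. Stop on reaching $\mathcal K_0$.

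When $a$ moves, add to $\sigma_1$ the increment of $a$ times $\partial_aG$ at the starting point. When $b$ moves, update $\sigma_2$ likewise with $\partial_bG$. Each splitting preserves the mean of the matrix and changes one column only, so it takes place along a rank-one line.

The derivatives used lie in $[0,3/2]$, and each of $a,b$ has total variation at most $3$ along any path. Hence $|\sigma_i|\le9/2$. The left side of (12) equals $-\delta^3/2$ for a move from $(t,t)$ to $(t+\delta,t)$, and vanishes for the other moves. Every final matrix is therefore within $\delta^2/2$ of $\mathcal K$.

Since $f^{qc}\le f$ is convex along rank-one lines [9], we get $I=f^{qc}(0)\le\delta^4/4$. Letting $\delta\to0$ gives $I=0$.

**Approximation by a short martingale.** Let $u=(u^1,u^2,u^3)\in S_h$ have energy $\eta\le1$, and extend it periodically. Then $\|\nabla u\|_2\le C$, while $\|\partial_2u^1\|_2$ and $\|\partial_1u^2\|_2$ are at most $\eta^{1/2}$. Use the points $x_k$ of Section 3.1 with $N=2$ and $r=1$, so that $\nabla u_0=0$.

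Consider the martingale $\nabla u_k(x_k)$. In each increment of its $(1,1)$ entry, average over the second coordinate of $\theta_k$. In each increment of its $(2,2)$ entry, average over the first coordinate. As in (5), the total squared error in the $(1,1)$ entry is

$$\sum_\omega|\widehat{\partial_1u^1}(\omega)|^2\sum_k\mu_k(\omega)^2\big(1-\operatorname{sinc}^2(r_k\omega_2)\big).$$

By (4) and $1-\operatorname{sinc}^2t\le2|t|$, the inner sum is at most $C|\omega_2|/|\omega|$. The squared error is thus at most $C\|\partial_1u^1\|_2\|\partial_2u^1\|_2\le C\eta^{1/2}$. The same bound holds for the $(2,2)$ entry.

Stop at $J=3\log_2(1/h)$. Since $\nabla u$ is constant on the simplices of the mesh,

$$\mathbb E|\nabla u(x_\infty)-\nabla u_J(x_J)|^2\le\mathbb E|\nabla u(x_\infty)-\nabla u(x_J)|^2\le C\,2^{-J}h^{-1}\|\nabla u\|_2^2\le Ch^2 .$$

Reveal the two coordinates of each $\theta_k$ one after the other. The modified entries then form a martingale in $\mathbb R^2$ that starts at the origin and has $2J$ steps, each changing one coordinate. Its final value $Y$ is within $C\varepsilon$ of $(\partial_1u^1,\partial_2u^2)(x_\infty)$ in $L^2$, where $\varepsilon=\eta^{1/4}+h$.

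Sum (12) along this martingale. The linear terms have mean zero, and the positive increments of $\chi$ add up to at least $\chi(Y)$. The inequalities of Hölder and Jensen give

$$\mathbb E\,G(Y)\le-\frac{(\mathbb E\,\chi(Y))^3}{8J^2}.\tag{13}$$

**Conclusion.** Choose measurably a point of $\mathcal K$ nearest to $\nabla u(x_\infty)$, with entries $a,b,\sigma_1,\sigma_2$. Since $\nabla u$ has mean zero, each of these entries has mean at most $\eta^{1/2}$ in absolute value. On $\mathcal K$ we have $G(a,b)=\sigma_1+\sigma_2$ and $3\chi(a,b)\ge1+a+b$. As $Y$ is within $C\varepsilon$ of $(a,b)$ in $L^2$, it follows that

$$\mathbb E\,G(Y)\ge-C\varepsilon,\qquad\mathbb E\,\chi(Y)\ge\tfrac13-C\varepsilon .$$

Together with (13), this forces $\varepsilon\ge cJ^{-2}$. Since $h=o(J^{-2})$, we conclude that $\eta\ge cJ^{-8}$ for small $h$. ∎

## 9 Conclusions

A chain of transport plans with matching marginals captures, up to a controlled error, the constraints on gradients that a single occupation measure misses. It gives convergent semidefinite lower bounds for vectorial variational problems and an algorithm for quasiconvex envelopes. It also shows that the worst-case finite element error lies between two negative powers of $\log(1/h)$.

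These results do not give a practical method, since the plans have a number of variables exponential in $K$. We have not determined the best logarithmic exponent. The growth assumption also excludes elastic energies that blow up as the determinant tends to zero, for which the truncation argument does not apply.
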